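\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}
\newtheorem{propo}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{corol}[teo]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\md}[2]{\langle #1\rangle_{#2}}

\title{Divergence of the Birkhoff normal form of the H\'enon\\ and standard maps via resonant periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether the Birkhoff normal form of a given area preserving map converges at an elliptic fixed point. We give a criterion that deduces its divergence, for almost every rotation number, from the twist condition and a lower bound for the first obstruction to the existence of curves of periodic points. The bound comes from an arithmetic argument that treats all the resonances of the same order at once. The criterion applies to the quadratic H\'enon map and to the standard map. For almost every value of the parameter their Birkhoff constants satisfy $\limsup \log|b_n|/(n\log n)=2$, and so their normal forms diverge.
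\end{abstract}

\section{Introduction and main results}

Near an elliptic fixed point with irrational rotation number, an analytic area preserving map is formally conjugate to a rotation whose angle depends on the radius. It has been known since the work of Siegel \cite{Si} that normalizing transformations diverge in general. Whether the \emph{normal form itself} can diverge is a more delicate question, raised by Eliasson. P\'erez-Marco \cite{PM} showed that, for fixed frequencies, it either always converges or generically diverges. Gong \cite{Go} and Yin \cite{Yi} found divergent examples with Liouville frequencies, Krikorian \cite{Kr} proved that divergence is generic, and Fayad \cite{Fa} constructed explicit entire Hamiltonians with divergent normal form.

These examples are obtained by adjusting infinitely many Taylor coefficients, so they give no information on a map fixed in advance. For the two basic models of the theory, the H\'enon map \cite{He} and the standard map \cite{Ch}, divergence is expected on heuristic and numerical grounds, see for instance \cite{STBG}. As far as we know it has not been proved, and no polynomial map with Diophantine rotation number and divergent normal form was known. In this paper we prove divergence for both models, for almost every value of the parameter, and we find the exact order of growth of the coefficients.

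We work with the area preserving maps
\begin{equation}\label{map}
F_\omega(x,y)=\big(y,\,-x+2y-Kf(y)\big),\qquad f(x)=x+g(x),\quad g(x)=\sum_{j\ge2}f_jx^j,
\end{equation}
where $f$ is a convergent real series that does not depend on $\omega$, and
\[
\nu=2\pi\omega,\qquad \lambda=e^{i\nu},\qquad K=2-2\cos\nu .
\]
The H\'enon map corresponds to $f(x)=x+x^2$ and the standard map to $f(x)=\sin x$. In the coordinates $(z,w)$ defined by
\begin{equation}\label{coor}
x=z+w,\qquad y=\lambda z+\lambda^{-1}w,
\end{equation}
the linear part of $F_\omega$ is $L_\lambda(z,w)=(\lambda z,\lambda^{-1}w)$, and the real plane is $w=\bar z$. Recall that, for $\omega$ irrational, a formal area preserving change of variables tangent to the identity transforms $F_\omega$ into its \emph{Birkhoff normal form}
\begin{equation}\label{bnf}
(z,w)\longmapsto\big(e^{i\Omega(zw)}z,\ e^{-i\Omega(zw)}w\big),\qquad \Omega(I)=\nu+\sum_{n\ge1}b_n(\omega)I^n,
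\end{equation}
see \cite[\S23]{SM}. The \emph{Birkhoff constants} $b_n(\omega)$ do not depend on the change of variables, and they are rational functions of $\lambda$. We measure their growth by
\[
\mathcal G(\omega)=\limsup_{n\to\infty}\frac{\log|b_n(\omega)|}{n\log n}.
\]
If $\mathcal G(\omega)>0$, then the series $\Omega$ has zero radius of convergence.

To state the criterion we need one more definition. Let $\zeta$ be a primitive $q$-th root of unity, $q\ge4$, and take $\lambda=\zeta$. A series $u(z)=z+a_2z^2+\cdots$ satisfying
\begin{equation}\label{curve}
u(\zeta z)+u(\zeta^{-1}z)-2u(z)+Kf(u(z))=0
\end{equation}
would give a formal curve $(u(z),u(\zeta z))$ of $q$-periodic points. Writing $[z^k]$ for the coefficient of $z^k$, this equation reads
\begin{equation}\label{rec}
D_k\,a_k=[z^k]\,g(u),\qquad D_k=\frac{\zeta+\zeta^{-1}-\zeta^k-\zeta^{-k}}{2-\zeta-\zeta^{-1}} .
\end{equation}
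It determines $a_2,\dots,a_{q-2}$, but $D_{q-1}=0$. We call the obstruction
\[
R_q(\zeta)=[z^{q-1}]\,g(u),
\]
which only involves $a_2,\dots,a_{q-2}$, the \emph{resonant coefficient}. As usual, $\varphi$ denotes Euler's function. Our criterion is the following.

\begin{teo}\label{T-main}
Consider the maps \eqref{map} with $(f_2,f_3)\ne(0,0)$. Assume that for each $\eta>0$ there is $\Lambda>0$ such that, for all large even $q$, the inequality
\begin{equation}\label{good}
|R_q(\zeta)|\ge q^{-\Lambda q}
\end{equation}
fails for at most $\eta\,\varphi(q)$ primitive $q$-th roots of unity. Then $\mathcal G(\omega)=2$ for Lebesgue almost every $\omega\in(0,1)$. In particular, for these values the Birkhoff normal form of $F_\omega$ diverges.
\end{teo}

The idea of excluding curves of periodic points comes from the non-integrability criterion of Cima, Gasull and Ma\~nosa \cite{CGM}, which develops an argument of Lowther for the Cohen map. There, a non-zero Birkhoff constant is played against the absence of continua of periodic points. To exclude the continua, the periodicity equations are complexified and only their leading part is kept. This leaves one system for each choice of signs, and all of them are handled at once by showing that a certain integer is odd. The use of the finiteness of periodic points against a convergent normalizing transformation goes back to Moser \cite{Mo}.

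A map can be non-integrable without this being visible in its normal form, so we need a quantitative obstruction to such curves. Equation \eqref{curve} resembles a leading part, in that it retains only the highest harmonic in each degree. The choices of signs are loosely analogous to the Galois conjugates of $\zeta$, and the odd determinant to a non-zero norm.

The first ingredient in the proof shows how the twist $b_1$ carries one resonant coefficient into all the later Birkhoff constants. That resonances act as poles is the mechanism behind \cite{STBG,Go,Kr}. What we need is the exact leading term.

\begin{teo}\label{T-pole}
Let $p/q$ be an irreducible fraction with $q\ge5$, and set $\zeta=e^{2\pi ip/q}$. Let $n\ge q-2$ and $m=n+3-q$. Then $b_n$ has a pole of order at most $m$ at $p/q$, and
\[
\lim_{t\to0}(2\pi t)^m\,b_n\Big(\frac pq+t\Big)=-(n+1)(n+2)\left(\frac{\tan(\pi p/q)\,R_q(\zeta)}{q}\right)^{2}\Big(-b_1\Big(\frac pq\Big)\Big)^{n+2-q}.
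\]
\end{teo}

The second ingredient is a tool for checking the hypothesis of Theorem~\ref{T-main}.

\begin{teo}\label{T-arith}
Assume that $(f_2,f_3)\ne(0,0)$, that $j!\,f_j\in\Z$ for all $j$, and that for some $\tau\in\{1,i\}$ all the numbers $\tau^{j-1}f_j$ are real and non-negative. Then, for every even $q\ge4$,
\begin{equation}\label{norm}
\prod_{\zeta}|R_q(\zeta)|\ge q^{-3q\,\varphi(q)},
\end{equation}
where $\zeta$ runs over the primitive $q$-th roots of unity. Moreover, the hypothesis of Theorem~\ref{T-main} holds with $\Lambda=6/\eta$.
\end{teo}

Our first application covers all the quadratic maps.

\begin{teo}\label{T-Henon}
There is a set $\mathcal H\subset(0,1)$ of full Lebesgue measure, formed by Diophantine numbers, with the following property. Let $F$ be a real polynomial map of the plane of degree $2$ and Jacobian determinant $1$, having a fixed point with eigenvalues $e^{\pm2\pi i\omega}$, $\omega\in\mathcal H$. Then the Birkhoff normal form of $F$ at this point diverges, and $\mathcal G(\omega)=2$.
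\end{teo}

The second one deals with the standard map.

\begin{teo}\label{T-standard}
For almost every $K\in(0,4)$, the Birkhoff normal form of
\[
(\theta,r)\longmapsto(\theta+r-K\sin\theta,\ r-K\sin\theta)
\]
at the origin diverges, and $\mathcal G=2$.
\end{teo}

From Theorem~\ref{T-Henon} we deduce that divergence is typical in each fixed degree. We also get a form of non-integrability that survives formal changes of variables.

\begin{corol}\label{C-poly}
Let $\omega\in\mathcal H$ and $d\ge2$. For almost every $(f_2,\dots,f_d)\in\R^{d-1}$, the map \eqref{map} with $f(x)=x+f_2x^2+\cdots+f_dx^d$ has $\mathcal G(\omega)=2$.
\end{corol}

\begin{corol}\label{C-formal}
For $\omega\in\mathcal H$, no real formal area preserving change of variables transforms the H\'enon map into an analytic map having an analytic first integral with a non-degenerate critical point at the origin.
\end{corol}

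We stress that our method does not show that the exceptional set of irrational rotation numbers is empty, and it does not decide any particular Diophantine value.

Section~\ref{S-prel} contains the preliminary results. In Section~\ref{SS-const} we give a recursion and an upper bound for the Birkhoff constants, and Sections~\ref{SS-pole} and~\ref{SS-arith} are devoted to Theorems~\ref{T-pole} and~\ref{T-arith}. Theorem~\ref{T-main} is proved in Section~\ref{S-main}. Section~\ref{S-Henon} treats the H\'enon map and Section~\ref{S-other} the remaining applications.

\section{Preliminary results}\label{S-prel}

\subsection{The Birkhoff constants and their size}\label{SS-const}

Set $s=zw$. The \emph{mode} of the monomial $z^jw^l$ is $j-l$, and $\md{U}{k}$ denotes the part of mode $k$ of a series $U$. We write
\[
d_k(\Theta)=2\cos\nu-2\cos k(\nu+\Theta),\qquad d_k=d_k(0)=4\sin\tfrac{(k+1)\nu}2\,\sin\tfrac{(k-1)\nu}2 .
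\]
Here trigonometric functions of multiples of $\nu$ are regarded as Laurent polynomials in $\lambda$. In this way the formulas make sense over any field $\K\supset\C$ containing an element $\lambda\ne0$ that is not a root of unity. We will use $\K=\C$ and $\K=\C((\delta))$.

We look for series $\Theta(s)$, with $\Theta(0)=0$, and $X=z+w+Y(z,w)$, where $Y$ has order at least $2$ and no terms of modes $\pm1$, such that
\begin{equation}\label{lind}
d_1(\Theta)\,z=K\md{g(X)}{1},\qquad d_k(\Theta)\,\md{X}{k}=K\md{g(X)}{k}\quad(k\ne\pm1).
\end{equation}
Note that $d_1(\Theta)=2\Theta\sin\nu+O(\Theta^2)$. If $Y$ is known up to degree $j$, then $g(X)$ is known up to degree $j+1$. The first equation gives $\Theta$ up to degree $j$ in $(z,w)$, and the others give $Y$ up to degree $j+1$. Hence \eqref{lind} has a unique solution. Define
\begin{equation}\label{action}
I(s)=\frac1{\sin\nu}\sum_{k\ge1}k\sin\big(k(\nu+\Theta)\big)\,\md{X}{k}\md{X}{-k}=s+O(s^2).
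\end{equation}

\begin{lem}\label{L-ident}
Let $\Phi$ be a formal area preserving map over $\K$, tangent to the identity, that transforms $F_\omega$ into a map of the form
\[
\mathcal N(z,w)=\big(\lambda e^{i\widehat\Theta(s)}z,\ \lambda^{-1}e^{-i\widehat\Theta(s)}w\big),\qquad\widehat\Theta(0)=0.
\]
Then $\widehat\Theta=\Theta\circ I^{-1}$.
\end{lem}

\begin{proof}
Set $\widehat X=x\circ\Phi$. From $F_\omega\circ\Phi=\Phi\circ\mathcal N$ we get $y\circ\Phi=\widehat X\circ\mathcal N$ and
\[
\widehat X\circ\mathcal N+\widehat X\circ\mathcal N^{-1}-2\widehat X+Kf(\widehat X)=0 .
\]
That is, $d_k(\widehat\Theta)\md{\widehat X}{k}=K\md{g(\widehat X)}{k}$ for all $k$. The change of variables $z'=\md{\widehat X}{1}$, $w'=\md{\widehat X}{-1}$ preserves the modes. By the uniqueness of the solution of \eqref{lind}, $\widehat X(z,w)=X(z',w')$ and $\widehat\Theta(s)=\Theta(s')$, where $s'=z'w'$.

It remains to see that $I(s')=s$. Since $\Phi$ preserves $dx\wedge dy=-2i\sin\nu\,dz\wedge dw$, the form $\Phi^*(x\,dy)+2i\sin\nu\,z\,dw$ is exact. Evaluate it on the vector field $i(z\partial_z-w\partial_w)$ and take the part of mode zero, which vanishes for an exact form. We obtain
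\[
\sum_{k\in\Z}ik\,\lambda^ke^{ik\widehat\Theta}\md{\widehat X}{k}\md{\widehat X}{-k}+2s\sin\nu=0 .
\]
Grouping the terms $k$ and $-k$ gives $I(s')=s$.
\end{proof}

Therefore $b_n$ is the $n$-th coefficient of $\Theta\circ I^{-1}$, and its computation only requires $Y$ up to degree $2n$. It is a polynomial in the $f_j$ and a rational function of $\lambda$. As a meromorphic function of $\omega\in\C$, \emph{its poles are rational numbers with denominator at most $2n+2$}.

The terms of degree two of $X$ are $f_2(z^2+w^2)/(3-K)-2f_2s$. The first equation in \eqref{lind} then gives
\begin{equation}\label{twist}
b_1(\omega)=\tan(\pi\omega)\left(3f_3-2f_2^2\,\frac{5-2K}{3-K}\right).
\end{equation}
So $b_1\not\equiv0$ when $(f_2,f_3)\neq(0,0)$.

\begin{lem}\label{L-upper}
For each $\sigma>0$ there is a constant $C$, depending only on $f$ and $\sigma$, with the following property. Let $n\ge1$, $N=2n+1$ and $0<\gamma\le\min(\sigma,1/N)$. If $\omega\in\C$ satisfies
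\[
|\operatorname{Im}\nu|\le1/N,\qquad \min\big(|\sin\nu|,|d_0|,|d_2|\big)\ge\sigma,\qquad |d_k|\ge\gamma\quad(3\le k\le N),
\]
then $|b_n(\omega)|\le(C/\gamma)^{2n}$.
\end{lem}

\begin{proof}
Set $r=c_0\gamma$ and $\|\sum c_{jl}z^jw^l\|=\sum|c_{jl}|r^{j+l}$. This norm is submultiplicative, additive over the modes, and it is not increased by truncation. We will choose first a constant $M$ and then a small $c_0$. Below, $C_0$ depends only on $f$ and $\sigma$, and $C_1,C_2,\dots$ may also depend on $M$.

We solve \eqref{lind} by iteration, starting from $Y=0$. Given $Y$, we compute $\Theta$ from the first equation, and then the new $Y$ from the other ones, truncated at degree $N$. Let us check that the bound $\|Y\|\le Mr^2$ is preserved. It implies
\[
g(X)=f_2(z+w)^2+E,\qquad \|E\|\le C_1r^3 .
\]
The first summand only has the modes $0,\pm2$. Hence $\|\md{g(X)}{1}/z\|\le C_1r^2$ and, since $|\sin\nu|\ge\sigma$, we get $\|\Theta\|\le C_2r^2$. For $|k|\le N$ it follows that
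\[
\|d_k(\Theta)-d_k\|\le C_3Nr^2\le C_3c_0^2\gamma\le\gamma/2 .
\]
So $\|d_k(\Theta)^{-1}\|\le2/\gamma$ for $k\ne\pm1$, and this norm is at most $2/\sigma$ for $k=0,\pm2$. The new $Y$ thus has norm at most
\[
C_0r^2+C_4r^3/\gamma=(C_0+C_4c_0)r^2 .
\]
This is at most $Mr^2$ if $M=C_0+1$ and $c_0$ is small.

After $N$ iterations, $Y$, $\Theta$ and the series $I$ given by \eqref{action} agree with the true ones up to degree $2n$, which suffices to compute $b_n$. They satisfy $\|\Theta\|\le1$ and $\|I-s\|\le C_5Nr^4\le r^2/4$. By Rouch\'e's theorem, $I$ has a holomorphic inverse from the disc of radius $r^2/2$ into the disc $|s|<r^2$. Cauchy's inequality for $\Theta\circ I^{-1}$ gives $|b_n|\le(2/r^2)^n$.
\end{proof}

\begin{corol}\label{C-upper}
Let $\mathcal D$ be the set of $\omega\in(0,1)$ such that $\inf_{j\ge1}j^{1+\varepsilon}\operatorname{dist}(j\omega,\Z)>0$ for all $\varepsilon>0$. Then $\mathcal D$ has full measure and, for any $f$, $\mathcal G(\omega)\le2$ on $\mathcal D$.
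\end{corol}

\begin{proof}
The first assertion follows from the Borel--Cantelli lemma. The arguments of the two sines in $d_k$ differ by $\nu$, so one of these sines has modulus at least $|\sin\nu|/2$. Hence, for $\omega\in\mathcal D$, Lemma~\ref{L-upper} applies with $\gamma=c\,N^{-1-\varepsilon}$, where $c=c(\omega,\varepsilon)>0$. This gives $\mathcal G(\omega)\le2+2\varepsilon$.
\end{proof}

\subsection{Poles of the Birkhoff constants. Proof of Theorem \ref{T-pole}}\label{SS-pole}

Set $\nu_0=2\pi p/q$ and $\nu=\nu_0+\delta$. We work over $\K=\C((\delta))$, with $\lambda=\zeta e^{i\delta}$. By Lemma~\ref{L-ident}, any area preserving normalization over $\K$, tangent to the identity, produces the Laurent expansions of the functions $b_n$ at $p/q$.

Give to $\delta^az^jw^l$, $a\in\Z$, the \emph{weight} $2a+j+l$. We only use series whose weights are bounded below. The bracket
\[
\{U,H\}=i(U_zH_w-U_wH_z)
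\]
of series of weights at least $W$ and $W'$ has weight at least $W+W'-2$. Hence, if $H$ has weight at least $3$ and order at least $2$ in $(z,w)$, the Lie series
\[
U\circ\exp(H)=U+\{U,H\}+\tfrac12\{\{U,H\},H\}+\cdots
\]
converges in the filtration by weights and defines an area preserving map $\exp(H)$. For the same reason we can use the Baker--Campbell--Hausdorff formula and the identity $\exp(\chi)^{-1}\circ\exp(H)\circ\exp(\chi)=\exp(H\circ\exp(\chi))$. If $h=h(s)$ and $U$ has mode $k$, then $\{U,h\}=ik\,h'(s)\,U$.

\medskip
\noindent\emph{Step 1: the resonant normal form.} The map $F_\omega$ is the shear $(x,y)\mapsto(x+Kg(y),y)$ followed by the linear part. Thus
\[
F_\omega=L_\lambda\circ\exp(S),\qquad S=\tan(\nu/2)\int_0^y g ,
\]
where $S$ has order at least $3$ and coefficients in $\C[[\delta]]$. Conjugation by $\exp(\chi)$, with $\chi$ homogeneous of degree $j\ge3$ in $(z,w)$, adds $\chi-\chi\circ L_\lambda$ to $S$, modulo terms of higher degree. If $\chi$ has mode $k$, this is $(1-\lambda^k)\chi$, and $1-\lambda^k$ is invertible in $\C[[\delta]]$ when $q\nmid k$. So, degree by degree, we remove from $S$ all the modes that are not multiples of $q$. Since $q\ge5$, what is left has order at least $4$.

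Now write $L_\lambda=L_\zeta\circ\exp(\delta s)$ and merge the two exponentials. We obtain an area preserving map $\Psi$, tangent to the identity, such that
\begin{equation}\label{res}
\Psi^{-1}\circ F_\omega\circ\Psi=L_\zeta\circ\exp(H),\qquad H=h(s)+P .
\end{equation}
Here $\Psi$ and $H$ have coefficients in $\C[[\delta]]$, all the modes of $P$ are non-zero multiples of $q$, and $h=\delta s+O(s^2)$. Consequently, for some $\beta,c,\tilde c\in\C$,
\[
h'(s)=\delta+\beta s+(\text{weight}\ge4),\qquad P=P_0+(\text{weight}>q),\qquad P_0=cz^q+\tilde cw^q .
\]

\medskip
\noindent\emph{Step 2: computation of $c$ and $\tilde c$.} In this step $\delta=0$. Apart from $cz^q$, each monomial of $H$ is divisible by $w^2$ or has degree greater than $q$. Therefore
\[
\exp(H)(z,0)=(z,-iqc\,z^{q-1})+O(z^q).
\]
Let $(x(z),y(z))$ be the curve $\Psi(z,0)$ written in the original coordinates, and set $e=-iqc\,\zeta^{-1}$. By \eqref{coor} and \eqref{res}, modulo $z^q$ we have
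\[
y(z)=x(\zeta z)+ez^{q-1},\qquad -x(z)+2y(z)-Kf(y(z))=y(\zeta z)+\zeta^{-1}ez^{q-1}.
\]
Eliminating $x$, we find that $u(z)=y(\zeta^{-1}z)=z+\cdots$ satisfies
\[
u(\zeta z)+u(\zeta^{-1}z)-2u(z)+Kf(u(z))=2qc\sin\nu_0\;z^{q-1}+O(z^q).
\]
So the coefficients of $u$ up to degree $q-2$ are those given by \eqref{rec}, and the terms of degree $q-1$ give $KR_q(\zeta)=2qc\sin\nu_0$. The same computation for the curve $\Psi(0,w)$ gives $KR_q(\zeta^{-1})=2q\tilde c\sin\nu_0$. Since $R_q(\zeta^{-1})=R_q(\zeta)$,
\begin{equation}\label{cc}
c=\tilde c=\frac{\tan(\nu_0/2)\,R_q(\zeta)}q .
\end{equation}

\medskip
\noindent\emph{Step 3: removal of the resonant terms.} From now on we allow division by $\delta$. We have
\[
\frac1{h'}=\frac1{\delta+\beta s}+(\text{weight}\ge0),\qquad \frac1{\delta+\beta s}=\sum_{j\ge0}\frac{(-\beta s)^j}{\delta^{j+1}},
\]
and the last series is homogeneous of weight $-2$. Let $\chi=\sum_{k\ne0}\md{P}{k}/(ikh')$. It has weight at least $q-2\ge3$, it satisfies $\{h,\chi\}=-P$, and $\exp(\chi)$ commutes with $L_\zeta$. Conjugation by $\exp(\chi)$ replaces $H$ by
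\[
H\circ\exp(\chi)=h+\tfrac12\{P,\chi\}+\tfrac13\{\{P,\chi\},\chi\}+\cdots=h+\tfrac12\{P_0,\chi_0\}+(\text{weight}>2q-4),
\]
where $\chi_0=c\,(z^q-w^q)/\big(iq(\delta+\beta s)\big)$. Here we have used that each bracket with $\chi$ raises the weight by at least $q-4\ge1$. From the identity $\{z^qv_1(s),w^qv_2(s)\}=iq\,(s^qv_1v_2)'$ we get
\[
\tfrac12\md{\{P_0,\chi_0\}}{0}=-c^2\frac{d}{ds}\left(\frac{s^q}{\delta+\beta s}\right),
\]
which is homogeneous of weight $2q-4$.

We now repeat the procedure. If the part of non-zero modes has weight at least $W\ge2q-4$, one step removes it and creates terms of weight at least $2W-4>W$. So the process converges. In the limit, $F_\omega$ is transformed into $L_\zeta\circ\exp(h_\infty(s))$ by an area preserving map tangent to the identity, with
\[
h_\infty=h-c^2\frac{d}{ds}\left(\frac{s^q}{\delta+\beta s}\right)+(\text{weight}>2q-4).
\]
By Lemma~\ref{L-ident}, $h_\infty'(s)=\delta+\sum_{n\ge1} b_ns^n$. The coefficient of $s$ gives $b_1(p/q)=\beta$. For $n\ge q-2$, since $h$ contains no negative powers of $\delta$, the coefficient of $s^n$ gives
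\[
b_n=-(n+1)(n+2)\,c^2(-\beta)^{n+2-q}\,\delta^{-m}+O(\delta^{1-m}).
\]
Together with \eqref{cc}, this proves the theorem.\qed

\subsection{Size of the resonant coefficients. Proof of Theorem \ref{T-arith}}\label{SS-arith}

For $\zeta=e^{2\pi ip/q}$ and $2\le k\le q-2$,
\begin{equation}\label{Dk}
D_k=\frac{\sin\frac{\pi(k-1)p}{q}\,\sin\frac{\pi(k+1)p}{q}}{\sin^2\frac{\pi p}{q}}=\zeta^{1-k}\,\frac{1-\zeta^{k-1}}{1-\zeta}\cdot\frac{1-\zeta^{k+1}}{1-\zeta}.
\end{equation}
Thus $D_k$ is an algebraic integer and $|D_k|\ge4/q^2$. Since the $f_j$ are rational, the numbers $R_q(\zeta)\in\Q(\zeta)$ are Galois conjugates of each other.

We first prove that they do not vanish. It suffices to do so for $p=1$, and then \eqref{Dk} shows that all the $D_k$ are positive. (Positivity of the divisors plays a similar role for the semi-standard map, see \cite{Da}.) Replacing $f(x)$ by $f(\tau x)/\tau$ multiplies $f_j$ by $\tau^{j-1}$ and $R_q$ by $\tau^{q-2}$. So, for this purpose, we may assume that all $f_j\ge0$. By induction, all $a_k\ge0$. If $f_2>0$, then $[z^k]g(u)>0$ for every $2\le k\le q-1$. If $f_3>0$, the same holds for every odd $k$ in this range. As $q$ is even, in both cases $R_q(\zeta)>0$.

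Next we bound the denominators. Set $\Delta_k=\prod_{j=2}^{k-1}D_j^{\lfloor k/j\rfloor}$. We claim that $k!\,\Delta_k\,[z^k]g(u)$ is an algebraic integer for $2\le k\le q-1$. By Fa\`a di Bruno's formula,
\[
k!\,[z^k]g(u)=\sum_{\{B_1,\dots,B_l\}} l!\,f_l\prod_{i=1}^l|B_i|!\,a_{|B_i|},
\]
where the sum runs over the partitions of $\{1,\dots,k\}$ into $l\ge2$ blocks, and $a_1=1$. By the induction hypothesis and \eqref{rec}, for $b<k$ the number $b!\,a_b\prod_{j=2}^{b}D_j^{\lfloor b/j\rfloor}$ is an algebraic integer. Since $\sum_i\lfloor|B_i|/j\rfloor\le\lfloor k/j\rfloor$ and $l!f_l\in\Z$, the claim follows.

Hence $(q-1)!\,\Delta_{q-1}R_q(\zeta)$ is a non-zero algebraic integer, and the product of its conjugates has modulus at least $1$. Also $\prod_\zeta|1-\zeta|\ge1$, so \eqref{Dk} gives $\prod_\zeta|D_j|\le4^{\varphi(q)}$. As $\sum_{j=2}^{q-2}(q-1)/j\le q\log q$, we conclude that
\[
\prod_\zeta|R_q(\zeta)|\ge\big(q^q\,4^{q\log q}\big)^{-\varphi(q)}\ge q^{-3q\varphi(q)},
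\]
which is \eqref{norm}.

To pass from the product to its factors we need an upper bound. Take $r=c_0/q^2$, with $c_0$ small and independent of $q$, and use the norm $\|\sum c_kz^k\|=\sum|c_k|r^k$. Let $u_k$ be the truncation of $u$ at degree $k\le q-2$. If $\|u_{k-1}-z\|\le r$, then $\|g(u_{k-1})\|\le Cr^2$ and, by \eqref{rec}, $\|u_k-z\|\le Cq^2r^2/4\le r$. By induction, $|R_q(\zeta)|\,r^{q-1}\le\|g(u_{q-2})\|\le Cr^2$. So $|R_q(\zeta)|\le q^{3q}$ for all $\zeta$ when $q$ is large.

The $\varphi(q)$ numbers $3q\log q-\log|R_q(\zeta)|$ are therefore non-negative, and by \eqref{norm} their mean is at most $6q\log q$. At most $\eta\varphi(q)$ of them can exceed $(6/\eta)\,q\log q$. For the remaining ones, \eqref{good} holds with $\Lambda=6/\eta$.\qed

\section{Proof of Theorem \ref{T-main}}\label{S-main}

Theorem~\ref{T-pole} describes $b_n$ only in the limit $\omega\to p/q$. The key step is to show that the pole is still felt at distances of order $q^{-2}$, when $n$ is a large fixed multiple of $q$. We use a variant of Cartan's minimum modulus estimate, in which it matters that the loss $\varepsilon$ can be made arbitrarily small. We write $|E|$ for the Lebesgue measure of $E\subset\R$.

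\begin{lem}\label{L-Cartan}
For each $\varepsilon>0$ there is $\theta\in(0,1/4]$ with the following property. If $\psi$ is holomorphic on the closed unit disc, $\psi(0)\ne0$ and $|\psi|\le e^T|\psi(0)|$, then $|\psi|\ge e^{-\varepsilon T}|\psi(0)|$ on a subset of $[-\theta,\theta]$ of measure at least $\theta$.
\end{lem}

\begin{proof}
We may assume $\psi(0)=1$. Let $t_1,\dots,t_J$ be the zeros of $\psi$ in $|t|<\sqrt\theta$. By Jensen's formula, $J\le2T/\log(1/\theta)$. Write $\psi=\psi_1\prod_j(1-t/t_j)$. On the unit circle $|1-t/t_j|\ge1$, so $|\psi_1|\le e^T$ on the disc. The function $T-\log|\psi_1|$ is harmonic and non-negative in $|t|<\sqrt\theta$, and it equals $T$ at the origin. Harnack's inequality gives $\log|\psi_1|\ge-4\sqrt\theta\,T$ for $|t|\le\theta$.

The mean over $[-\theta,\theta]$ of the negative part of $\log|1-t/t_j|$ is at most $2$. Indeed, if $|t_j|>2\theta$, then $|1-t/t_j|\ge1/2$. Otherwise, we use that the integral of this negative part over $\R$ is at most $2|t_j|\le4\theta$. Hence $\sum_j\log|1-t/t_j|\ge-4J$ on at least half of the interval. On this set,
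\[
\log|\psi|\ge-\left(4\sqrt\theta+\frac8{\log(1/\theta)}\right)T,
\]
and it suffices to take $\theta$ small.
\end{proof}

\begin{propo}\label{P-local}
Let $\mathcal J\subset(0,1)\setminus\{\frac13,\frac12,\frac23\}$ be a compact interval on which $b_1$ does not vanish. Let $\Lambda>0$ and $0<\varepsilon<1$. There are an integer $A\ge2$ and $\kappa>0$ such that the following holds for all large $q$. If $p/q\in\mathcal J$ is irreducible and $\zeta=e^{2\pi ip/q}$ satisfies \eqref{good}, then
\[
|b_n(\omega)|\ge n^{(2-16\varepsilon)n},\qquad n=Aq,
\]
on a set of real numbers $\omega$ of measure at least $\kappa/q^2$, contained in $|\omega-p/q|\le1/(8q^2)$.
\end{propo}

\begin{proof}
Fix an integer $A\ge\max(2,2\Lambda)/\varepsilon$, and set
\[
n=Aq,\qquad m=n+3-q,\qquad\rho=\frac1{4q(n+1)},\qquad\psi(t)=(2\pi t)^m\,b_n\Big(\frac pq+t\Big).
\]
All the estimates below hold for $q$ large, uniformly in $p$. Any other fraction with denominator at most $2n+2$ lies at distance at least $2\rho$ from $p/q$. So, by Theorem~\ref{T-pole}, $\psi$ is holomorphic on $|t|\le\rho$.

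Let $\omega=p/q+t$ with $|t|=\rho$. Then $\operatorname{dist}(j\omega,\Z)\ge\rho$ for $1\le j\le2n+2$. Since $|\sin\pi\xi|\ge2\operatorname{dist}(\xi,\Z)$ for all $\xi\in\C$, we get $|d_k|\ge\rho^2$ for $3\le k\le2n+1$. Moreover $|\operatorname{Im}\nu|\le2\pi\rho\le1/(2n+1)$. Thus Lemma~\ref{L-upper} applies with $\gamma=\rho^2$ and with $\sigma$ depending only on $\mathcal J$. By the maximum principle,
\[
|\psi(t)|\le(C/\rho^2)^{2n}\le n^{9n}\qquad\text{for }|t|\le\rho .
\]
On the other hand, $|b_1(\omega)|$ and $|\tan\pi\omega|$ are bounded below on $\mathcal J$, and $2\Lambda q\le\varepsilon n$. Hence Theorem~\ref{T-pole} and \eqref{good} give, for a constant $C'$ depending only on $f$ and $\mathcal J$,
\[
|\psi(0)|\ge (C')^{-n}\,q^{-2\Lambda q}\ge n^{-2\varepsilon n}.
\]

We apply Lemma~\ref{L-Cartan} to $t\mapsto\psi(\rho t)$, with $T=11\,n\log n$. It gives $|\psi|\ge n^{-13\varepsilon n}$ on a subset of $[-\theta\rho,\theta\rho]$ of measure at least $\theta\rho$. We also have $2\pi\rho\le n^{-2+\varepsilon}$ and $m\ge(1-\varepsilon)n$. So, for $t\neq0$ in that subset,
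\[
\Big|b_n\Big(\frac pq+t\Big)\Big|\ge n^{-13\varepsilon n}\,n^{(2-\varepsilon)(1-\varepsilon)n}\ge n^{(2-16\varepsilon)n}.
\]
Finally, $\kappa/q^2\le\theta\rho\le1/(8q^2)$ with $\kappa=\theta/(8A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-main}]
By Corollary~\ref{C-upper}, we only have to prove that $\mathcal G\ge2$ almost everywhere. Assume the contrary. By \eqref{twist}, $b_1$ has finitely many zeros in $(0,1)$. So there are $\varepsilon\in(0,1)$, an integer $n_0$, an interval $\mathcal J$ as in Proposition~\ref{P-local}, and a compact set $E$ of irrational numbers in the interior of $\mathcal J$, such that $|E|>0$ and
\begin{equation}\label{bad}
|b_n(\omega)|<n^{(2-16\varepsilon)n}\qquad\text{for all }\omega\in E,\ n\ge n_0 .
\end{equation}
Take $\eta=|E|/4$. Let $\Lambda$ be given by the hypothesis of the theorem, and let $A$ and $\kappa$ be given by Proposition~\ref{P-local}.

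For $\alpha>0$ small, the open $\alpha$-neighborhood $E_\alpha$ of $E$ is a finite union of intervals contained in $\mathcal J$. By M\"obius inversion, the number of irreducible fractions $p/q$ in $E_\alpha$ is $(|E_\alpha|+o(1))\,\varphi(q)$ as $q\to\infty$. Hence, for each large even $q$, at least $|E|\varphi(q)/4$ of these fractions satisfy \eqref{good}. For each one, Proposition~\ref{P-local} provides a set of measure at least $\kappa/q^2$, which by \eqref{bad} is contained in $E_{2\alpha}\setminus E$.

Let $q$ run over the even numbers in $(Q,2Q]$, with $Q$ large. The above sets are pairwise disjoint, because distinct fractions satisfy
\[
\Big|\frac pq-\frac{p'}{q'}\Big|\ge\frac1{qq'}>\frac1{8q^2}+\frac1{8q'^2}.
\]
Therefore
\[
|E_{2\alpha}\setminus E|\ge\frac{\kappa|E|}4\sum_{\substack{Q<q\le2Q\\ q\text{ even}}}\frac{\varphi(q)}{q^2}.
\]
The sum of $\varphi(q)$ over the even $q\le x$ is asymptotic to $x^2/\pi^2$, so the last sum tends to $2\log2/\pi^2$ as $Q\to\infty$. Thus $|E_{2\alpha}\setminus E|$ is bounded below by a positive constant independent of $\alpha$. This is impossible, since $E$ is compact and so $|E_{2\alpha}\setminus E|\to0$ as $\alpha\to0$.
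\end{proof}

\section{Divergence for the H\'enon map}\label{S-Henon}

We need the following classical reduction, see \cite{He}. We include its short proof.

\begin{lem}\label{L-quad}
A real polynomial map of the plane of degree $2$ and Jacobian determinant $1$, having a fixed point with non-real eigenvalues $e^{\pm i\nu}$, is affinely conjugate to the map \eqref{map} with $f(x)=x+x^2$.
\end{lem}

\begin{proof}
Place the fixed point at the origin and write the map as $L\circ(\mathrm{Id}+V)$, with $L$ linear and $V\ne0$ homogeneous of degree two. The condition on the Jacobian gives $\operatorname{div}V=0$ and $\det DV=0$. So $V$ is the Hamiltonian vector field of a binary cubic form with zero Hessian, that is, of the cube of a linear form $\ell$. Hence $V=\ell^2v$, with $v\ne0$ and $\ell(v)=0$.

As $L$ has no real eigenvectors, $a=\ell(Lv)\ne0$, and $x=\ell\circ L^{-1}$, $y=\ell$ are linear coordinates. Using $L+L^{-1}=2\cos\nu\,\mathrm{Id}$, the map becomes $(y,-x+2y\cos\nu+ay^2)$. It remains to multiply both coordinates by $-a/K$.
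\end{proof}

\begin{proof}[Proof of Theorem \ref{T-Henon}]
The function $f(x)=x+x^2$ satisfies the hypotheses of Theorem~\ref{T-arith} with $\tau=1$. By Theorem~\ref{T-main}, the set $\mathcal H$ of those $\omega\in\mathcal D$ for which $\mathcal G(\omega)=2$ has full measure. An affine conjugation can only rescale the variable $I$ in \eqref{bnf} and change the sign of $\Omega$, and this does not alter $\mathcal G$. The result follows from Lemma~\ref{L-quad}.
\end{proof}

\section{Other applications}\label{S-other}

\begin{proof}[Proof of Theorem \ref{T-standard}]
In the coordinates $x=\theta-r$, $y=\theta$, the standard map is \eqref{map} with $f(x)=\sin x$. Here $f_3=-1/6$, and $i^{j-1}j!\,f_j$ equals $1$ for $j$ odd and $0$ for $j$ even. So Theorem~\ref{T-arith} applies with $\tau=i$, and Theorem~\ref{T-main} gives $\mathcal G(\omega)=2$ for almost every $\omega$. To finish, note that $\omega\mapsto K=4\sin^2\pi\omega$ is a diffeomorphism from $(0,1/2)$ onto $(0,4)$.
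\end{proof}

The same argument applies, for instance, to $x\pm x^3$, $e^x-1$, $\sinh x$ and $\tan x$. In the next proof we follow the idea of P\'erez-Marco's dichotomy \cite{PM}.

\begin{proof}[Proof of Corollary \ref{C-poly}]
By Corollary~\ref{C-upper}, $\mathcal G(\omega)\le2$ for all values of the coefficients. Replacing $f(x)$ by $f(tx)/t$ multiplies $f_j$ by $t^{j-1}$ and $b_n$ by $t^{2n}$. Hence $b_n(\omega)$ is a polynomial of degree at most $2n$ in $(f_2,\dots,f_d)$.

Consider a line of $\R^{d-1}$ through the point $(1,0,\dots,0)$, which corresponds to the H\'enon map. Assume that $\mathcal G(\omega)<2$ on a subset of positive measure of this line. Then there are $\mu<2$, $n_0$ and a bounded set $E$ of positive measure on which $|b_n|\le n^{\mu n}$ for all $n\ge n_0$. Remez's inequality \cite{BE} implies that a polynomial of degree at most $k$ on an interval $J\supset E$ satisfies $\sup_J|P|\le(4|J|/|E|)^k\sup_E|P|$. It follows that $|b_n|\le C^nn^{\mu n}$ at $(1,0,\dots,0)$, in contradiction with $\omega\in\mathcal H$.

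So the exceptional set meets each of these lines in a null set, and we conclude by integrating in polar coordinates.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C-formal}]
Assume that the H\'enon map is formally transformed into an analytic map $G$ with such a first integral $V$. Then $G$ preserves area. The quadratic part of $V$ is invariant under an irrational rotation, and so it is definite. By the area preserving version of the Morse lemma \cite{Ve}, there are analytic coordinates, with constant Jacobian, in which $V$ is a function of $z\bar z$.

In these coordinates $G$ preserves the area and each circle centered at the origin, so it acts on each circle as a rotation. Hence $G(z)=ze^{i\widetilde\Omega(z\bar z)}$, with $\widetilde\Omega$ convergent. By the uniqueness of the Birkhoff normal form, $\widetilde\Omega$ coincides with the series $\Omega$ of the H\'enon map up to the sign and a rescaling of its variable. This contradicts Theorem~\ref{T-Henon}.
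\end{proof}

\begin{thebibliography}{99}

\bibitem{BE} P.~Borwein, T.~Erd\'elyi. \emph{Polynomials and Polynomial Inequalities}. Springer, New York, 1995.

\bibitem{Ch} B.~V.~Chirikov. A universal instability of many-dimensional oscillator systems. \emph{Phys. Rep.} 52 (1979), 263--379.

\bibitem{CGM} A.~Cima, A.~Gasull, V.~Ma\~nosa. Non-integrability of measure preserving maps via Lie symmetries. \emph{J. Differential Equations} 259 (2015), 5115--5136.

\bibitem{Da} A.~M.~Davie. The critical function for the semistandard map. \emph{Nonlinearity} 7 (1994), 219--229.

\bibitem{Fa} B.~Fayad. Lyapunov unstable elliptic equilibria. \emph{J. Amer. Math. Soc.} 36 (2023), 81--106.

\bibitem{Go} X.~Gong. Existence of divergent Birkhoff normal forms of Hamiltonian functions. \emph{Illinois J. Math.} 56 (2012), 85--94.

\bibitem{He} M.~H\'enon. Numerical study of quadratic area-preserving mappings. \emph{Quart. Appl. Math.} 27 (1969), 291--312.

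\bibitem{Kr} R.~Krikorian. On the divergence of Birkhoff normal forms. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 135 (2022), 1--181.

\bibitem{Mo} J.~Moser. On the integrability of area preserving Cremona mappings near an elliptic fixed point. \emph{Bol. Soc. Mat. Mexicana} (2) 5 (1960), 176--180.

\bibitem{PM} R.~P\'erez-Marco. Convergence or generic divergence of the Birkhoff normal form. \emph{Ann. of Math.} 157 (2003), 557--574.

\bibitem{STBG} G.~Servizi, G.~Turchetti, G.~Benettin, A.~Giorgilli. Resonances and asymptotic behavior of Birkhoff series. \emph{Phys. Lett. A} 95 (1983), 11--14.

\bibitem{Si} C.~L.~Siegel. \"Uber die Existenz einer Normalform analytischer Hamiltonscher Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung. \emph{Math. Ann.} 128 (1954), 144--170.

\bibitem{SM} C.~L.~Siegel, J.~K.~Moser. \emph{Lectures on Celestial Mechanics}. Springer, Berlin, 1971.

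\bibitem{Ve} J.~Vey. Sur le lemme de Morse. \emph{Invent. Math.} 40 (1977), 1--9.

\bibitem{Yi} W.~Yin. Divergent Birkhoff normal forms of real analytic area preserving maps. \emph{Math. Z.} 280 (2015), 1005--1014.

\end{thebibliography}

\end{document}
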